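\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\I{\mathbf{I}}
\def\M{\mathbf{M}}
\def\N{\mathbf{N}}
\def\diam{\operatorname{diam}}
\def\rest{\,\llcorner\,}

\begin{document}

\title[Nilpotent covers of bounded degree]{Lipschitz control of homology and nilpotent covers of almost non-negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Kapovitch, Petrunin and Tuschmann proved that an almost non-negatively curved $n$-manifold has a finite cover which is a nilpotent space, and asked whether the degree of the cover can be bounded in terms of $n$. We show that it can. This rests on a deformation theorem for integral currents whose constants depend only on the dimension, the diameter and a lower bound of sectional curvature, so that it survives collapsing. We also obtain a vanishing theorem for homology with rank one local coefficients over any field, and a finiteness theorem for the action of Lipschitz maps on homology, torsion included.
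\end{abstract}

\maketitle

\section{Introduction}

A closed connected manifold $M^n$ is \emph{almost non-negatively curved} if it carries metrics with $\mathrm{sec}\geq -1$ and arbitrarily small diameter. The class contains all non-negatively curved manifolds and all nilmanifolds, and it is closed under finite covers. Gromov \cite{G1,G2} showed that the number of generators of $\pi_1(M)$, and the total Betti number over any field, are bounded in terms of $n$. Yamaguchi \cite{Y} showed that a finite cover of $M$ fibers over a torus of dimension $b_1(M)$, and Fukaya-Yamaguchi \cite{FY} proved that $\pi_1(M)$ is virtually nilpotent.

Recall that a connected CW complex is a \emph{nilpotent space} if its fundamental group is nilpotent and acts nilpotently on each higher homotopy group. The results above were strengthened by Kapovitch-Petrunin-Tuschmann as follows.

\begin{thm}[{\cite[Theorems A, B, C]{KPT}}]\label{thm:KPT}
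Suppose $M^n$ is almost non-negatively curved. Then
\begin{enumerate}
\item[(i)] some finite cover of $M$ is a nilpotent space;
\item[(ii)] $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$;
\item[(iii)] some finite cover of $M$ is a fiber bundle over a nilmanifold, with closed simply connected fiber.
\end{enumerate}
\end{thm}

See the recent work of Wang \cite{W} for an extension of (iii) to almost non-negative Ricci curvature under a fixed lower bound of sectional curvature.

The bound in (ii) is uniform, while (i) comes with no bound. Right after stating (i), the authors of \cite{KPT} ask whether the degree of this cover can be estimated by the dimension alone. The difficulty is torsion. They control the action of $\pi_1(M)$ on $H^*(\tilde M;\Z)$ modulo torsion by norms of differential forms. The torsion subgroup is invisible to forms, and its order is unbounded already among simply connected positively curved $7$-manifolds. Our first main result answers the question.

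\begin{thm}\label{thm:main}
For each $n$ there is $C(n)$ such that every almost non-negatively curved $n$-manifold has a cover of degree at most $C(n)$ which is a nilpotent space.
\end{thm}

To our knowledge, this is new even under $\mathrm{sec}\geq0$. It does not follow formally from Gromov's bounds and Theorem~\ref{thm:KPT}. Indeed, for an odd prime $p$ let $F_p$ be the simply connected spin $5$-manifold with $H_2(F_p)=(\Z/p)^2$. By Barden \cite{B}, it has a diffeomorphism inducing $\mathrm{diag}(\lambda,\lambda^{-1})$ on $H_2$, where $\lambda$ generates $\F_p^*$. The mapping torus has fundamental group $\Z$ and satisfies (i)--(iii), and all its finite covers have total Betti number at most $12$ over every field. But its smallest nilpotent cover has degree $p-1$. By Theorem~\ref{thm:main}, it is not almost non-negatively curved when $p$ is large.

We deduce Theorem~\ref{thm:main} from the following vanishing theorem. Its constants do not depend on the field, and we will use it in positive characteristic.

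\begin{thm}\label{thm:vanish}
There are $\e(n)>0$ and $N(n)\in\mathbb{N}$ with the following property. Suppose $(M^n,g)$ is closed and connected, with $\mathrm{sec}\geq-1$ and $\diam(M)\leq\e(n)$. If $\K$ is a field and $\chi:\pi_1(M)\to\K^*$ is a character with $\chi^{N(n)}\neq1$, then $H_*(M;\K_\chi)=0$.
\end{thm}

For real coefficients, see Chen's vanishing theorem for Morse-Novikov cohomology \cite{C}.

The second part of our results makes Gromov's Betti number theorem metric, for manifolds of any bounded diameter. We write $\M$ for the mass of a current.

\begin{thm}\label{thm:deform}
Given $n$ and $D$, there is $C$ with the following property. If $(M^n,g)$ is closed with $\mathrm{sec}\geq-1$ and $\diam(M)\leq D$, then for each $k$ there is a group $\Lambda_k$ of integral $k$-cycles, with at most $C$ generators, such that every integral $k$-cycle $T$ can be written as
\[
T=P+\partial S,\qquad P\in\Lambda_k,\qquad \M(P)+\M(S)\leq C\,\M(T),
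\]
where $S$ is an integral current.
\end{thm}

\begin{thm}\label{thm:lip}
Given $n$, $D$ and $L$, there is a finite set $\mathcal{P}\subset\Z[t]$ of monic polynomials with the following property. If $(M^n,g)$ is closed with $\mathrm{sec}\geq-1$ and $\diam(M)\leq D$, and $f:M\to M$ is $L$-Lipschitz, then there is $Q\in\mathcal{P}$ such that $Q(f_*)=0$ on $H_*(M;G)$ for every abelian group $G$.
\end{thm}

Neither statement assumes a lower bound of volume. The closest earlier results we know are of two kinds. Weiss \cite{We} showed that such a manifold is dominated by a CW complex with a bounded number of cells, without metric control of the maps. Mitsuishi-Yamaguchi \cite{MY} obtained Lipschitz control of homotopies, in the non-collapsed case.

One of our estimates has a counterpart in the work of Chan-Lee-Li \cite{CLL} on volume growth of three-manifolds. They work with the Busemann function $b$, which is comparable to the distance $\rho$ at all large scales at once. In the proof of their Minkowski inequality \cite[Proposition 3.4]{CLL}, convexity along radial geodesics turns this comparison into a pointwise lower bound for $\langle\nabla b,\nabla\rho\rangle$. We use such a bound for a Busemann function truncated at radius $R$, in any dimension. As long as $b>\rho/2$, its gradient flow shrinks balls at a definite speed, while the logarithm of its Lipschitz constant grows only at rate $O(1/R)$. Hence any number of smaller scales can be crossed at bounded total cost. The comparison $b>\rho/2$ can fail only boundedly often, and this allows an induction.

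The packing argument in Lemma~\ref{lma:string} and the dichotomy in Proposition~\ref{prop:compress} are Gromov's \cite{G2}, with the failure of $b>\rho/2$ in place of his critical points. Producing Lipschitz maps from gradient flows of distance functions goes back to Sharafutdinov \cite{S}. It is also the method of \cite{KPT}, from which we borrow the use of integer polynomials with bounded roots. Slicing at a generic level is as in Federer-Fleming \cite{FF}.

\section{Properties of local Busemann functions}\label{sec:buse}

In Sections~\ref{sec:buse}--\ref{sec:lip}, unless stated otherwise, $(M^n,g)$ is complete, connected and non-compact, with $\mathrm{sec}\geq-1$. Closed manifolds will be handled by taking the product with $\R$. For $q\in M$ and $0<R\leq1$, put
\[
\rho_q:=d(q,\cdot),\qquad b_{q,R}:=R-d(\cdot,M\setminus B(q,R)).
\]
Hessian comparison and $\coth(R/2)\leq 3/R$ give, in the barrier sense,
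\begin{equation}\label{eqn:hess}
\nabla^2\rho_y\leq 3R^{-1}g\qquad\text{on }\{\rho_y\geq R/2\},\quad y\in M.
\end{equation}

\begin{lma}\label{lma:buse}
The function $b=b_{q,R}$ has the following properties.
\begin{enumerate}
\item[(i)] It is $1$-Lipschitz and $b(q)=0$.
\item[(ii)] $\nabla^2b\geq-3R^{-1}g$ on $B(q,R/2)$, in the barrier sense.
\item[(iii)] If $\rho_q(x)<R\leq\rho_q(y)$, then $d(x,y)\geq\rho_q(y)-b(x)$.
\end{enumerate}
\end{lma}
\begin{proof}
Property (i) is clear, and (ii) follows from \eqref{eqn:hess}. For (iii), a minimizing geodesic from $x$ to $y$ meets $\{\rho_q=R\}$ at a point $w$. Then $d(x,w)\geq R-b(x)$ and $d(w,y)\geq\rho_q(y)-R$.
\end{proof}

We call $x\neq q$ a \emph{$(q,R)$-exceptional point} if $b_{q,R}(x)\leq\frac12\rho_q(x)$.

\begin{lma}\label{lma:flow}
Let $0<s<r\leq R/30$, and suppose that $\{s\leq\rho_q\leq r\}$ contains no $(q,R)$-exceptional point. Then there is a smooth flow $\Phi_t$ on $M$ such that for all $x\in\bar B(q,r)$ and $t\geq0$,
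\[
\rho_q(\Phi_tx)\leq\max\{s,\rho_q(x)-t/4\},\quad |\partial_t\Phi_t(x)|\leq2,\quad |d\Phi_t|_x\leq e^{4t/R}.
\]
\end{lma}
\begin{proof}
By Lemma~\ref{lma:buse} and the smoothing of Greene-Wu \cite[Section 2]{GW}, there is a smooth function $\beta$ near $\bar B(q,2r)$ with
\[
|\beta-b_{q,R}|\leq s/20,\qquad|\nabla\beta|\leq2,\qquad\nabla^2\beta\geq-4R^{-1}g.
\]
Let $\gamma:[0,\ell]\to M$ be a unit speed minimizing geodesic from $q$, with $s\leq\ell\leq r$. Since $(\beta\circ\gamma)''\geq-4/R$ and $\gamma(\ell)$ is not exceptional,
\begin{equation}\label{eqn:radial}
\langle\nabla\beta,\gamma'(\ell)\rangle\geq\frac{\beta(\gamma(\ell))-\beta(q)}{\ell}-\frac{2\ell}{R}\geq\frac12-\frac1{10}-\frac1{15}>\frac14.
\end{equation}
Let $\Phi_t$ be the flow of a compactly supported vector field which equals $-\nabla\beta$ on $\bar B(q,2r)$. By \eqref{eqn:radial} and the first variation formula, the upper right derivative of $\rho_q$ along a flow line is less than $-1/4$ at every point of $\{s\leq\rho_q\leq r\}$. This gives the first estimate. In particular, flow lines stay in $\bar B(q,r)$, and the other two estimates follow from the bounds on $\nabla\beta$ and $\nabla^2\beta$.
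\end{proof}

A \emph{string} at $q$ is a finite sequence $x_1,\dots,x_j$ such that the numbers $\rho_a:=\rho_q(x_a)$ lie in $(0,1]$ and
\[
\rho_c\leq\rho_a/30,\qquad d(x_a,x_c)\geq\rho_a-\rho_c/2\qquad\text{whenever }a<c.
\]
Let $\nu(q,R)\geq0$ be the largest length of a string at $q$ contained in $M\setminus B(q,R)$.

\begin{lma}\label{lma:string}
There is $J=J(n)$ such that $\nu(q,R)\leq J$. If some $(q,R)$-exceptional point $x$ satisfies $0<s\leq\rho_q(x)\leq R/30$, then $\nu(q,s)\geq\nu(q,R)+1$.
\end{lma}
\begin{proof}
Given a string, choose a minimizing geodesic from $q$ to each $x_a$. Let $\alpha$ be the angle between those to $x_a$ and $x_c$, where $a<c$. Applying \eqref{eqn:hess} to $\rho_{x_a}$ along the second geodesic gives
\[
\rho_a-\frac{\rho_c}{2}\leq d(x_a,x_c)\leq\rho_a-\rho_c\cos\alpha+\frac{3\rho_c^2}{2\rho_a}.
\]
Hence $\cos\alpha\leq11/20$, which bounds the length of the string in terms of $n$. By Lemma~\ref{lma:buse}(iii), the point $x$ can be appended to any string contained in $M\setminus B(q,R)$. This proves the second assertion.
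\end{proof}

For $0<r\leq1/100$, define the \emph{depth} of the ball $\bar B(p,r)$ by
\[
\nu^*(p,r):=\min\{\nu(q,100r):q\in\bar B(p,4r)\}\in\{0,\dots,J\}.
\]
The next proposition deforms any ball, with absolute Lipschitz bounds, into a point or into a union of deeper balls.

\begin{prop}\label{prop:compress}
Let $0<r\leq1/100$. There is a homotopy $h:[0,\tau]\times\bar B(p,r)\to\bar B(p,5r)$, starting from the inclusion and made of finitely many smooth homotopies, such that $\tau\leq21r$, $|\partial_th|\leq2$, $|dh_t|\leq6$, and one of the following holds.
\begin{enumerate}
\item[(a)] $h_\tau$ is constant.
\item[(b)] $h_\tau$ takes values in a ball $\bar B(p',r')$ with $0<r'\leq r$ and $\bar B(p',2r')\subset\bar B(p,4r)$, and
\[
\nu^*(y,r'/200)\geq\nu^*(p,r)+1\qquad\text{for all }y\in\bar B(p',r').
\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $R=100r$, $r_i=2^{-i}r$ and $p_0=p$. The radius $R$ stays fixed throughout. Suppose that $p_i$ has been chosen with $d(p,p_i)\leq4r-4r_i$.

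Assume first that for some $q\in\bar B(p_i,2r_i)$, the annulus $\{r_i/2\leq\rho_q\leq3r_i\}$ has no $(q,R)$-exceptional point. Then set $p_{i+1}=q$, so that $d(p,p_{i+1})\leq4r-4r_{i+1}$. Since
\[
\bar B(p_i,r_i)\subset\bar B(q,3r_i)\subset\bar B(p,5r),
\]
Lemma~\ref{lma:flow} moves $\bar B(p_i,r_i)$ into $\bar B(p_{i+1},r_{i+1})$ in time $10r_i$, within $\bar B(p,5r)$. However many of these flows are concatenated, the total time is at most $20r$. The differential of the concatenation therefore has norm at most $e^{80r/R}<3$.

If the process never stops, take $i$ so large that $r_i$ is less than the injectivity radius at $p_i$, and the geodesic contraction of $\bar B(p_i,r_i)$ has differential of norm at most $2$. This is possible because the $p_i$ stay in a compact set. Appending this contraction, run for time $r_i$, gives (a).

If the process stops at $i$, put $p'=p_i$ and $r'=r_i$. For each $q\in\bar B(p',2r')$ there is then a $(q,R)$-exceptional point $x$ with $r'/2\leq\rho_q(x)\leq3r'\leq R/30$. As $q\in\bar B(p,4r)$, Lemma~\ref{lma:string} gives $\nu(q,r'/2)\geq\nu^*(p,r)+1$. This implies (b).
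\end{proof}

\section{A deformation theorem for integral currents}\label{sec:deform}

For a compact set $X\subset M$, let $X^r$ be its closed $r$-neighborhood. Let $\I_k(X)$ be the group of integral $k$-currents in $M$ supported in $X$; it is zero for $k<0$ and for $k>n$. Put
\[
\N_r(T):=\M(T)+r\,\M(\partial T).
\]
We use three standard facts, see \cite[4.1.9, 4.1.14, 4.2.1, 4.4.1]{Fe} and \cite{FF}.

First, let $u$ be $1$-Lipschitz. For almost every $t$, the current $T\rest\{u\leq t\}$ is integral, and the slice
\[
\langle T,u,t\rangle:=\partial(T\rest\{u\leq t\})-(\partial T)\rest\{u\leq t\}
\]
is supported in $\operatorname{spt}T\cap\{u=t\}$. Moreover $\int\M\langle T,u,t\rangle\,dt\leq\M(T)$.

Second, for a homotopy $h$ as in Proposition~\ref{prop:compress}, the homomorphism $HT:=-h_\#([0,\tau]\times T)$ satisfies
\begin{equation}\label{eqn:homotopy}
\begin{gathered}
T=(h_\tau)_\#T+H\partial T+\partial HT,\\
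\M((h_\tau)_\#T)+r^{-1}\M(HT)\leq C(n)\M(T).
\end{gathered}
\end{equation}

Third, for an open set $U\subset M$, the natural map from Lipschitz singular chains to compactly supported integral currents in $U$ is an isomorphism on homology. Both complexes are torsion free, so the same holds with any coefficients.

\subsection{Lattices of currents}

By a \emph{lattice} we mean a finitely generated subgroup of some $\I_k(X)$. It is free abelian.

\begin{lma}\label{lma:basis}
Let $\Lambda$ be a lattice of rank $m$. Its real span in the space of currents has dimension $m$. For any norm on this span, $\Lambda$ has a basis $e_1,\dots,e_m$ such that
\begin{equation}\label{eqn:reduced}
\sum_i|a_i|\,\|e_i\|\leq C(m)\Big\|\sum_ia_ie_i\Big\|\qquad\text{for all }a\in\R^m.
\end{equation}
\end{lma}
\begin{proof}
Represent a basis of $\Lambda$ by integer multiplicity functions on a common oriented rectifiable set. The real relations among them are then the solutions of a linear system with integer coefficients. Since there is no non-trivial integer relation, there is no real one.

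By John's theorem we may assume that the norm is Euclidean. Hermite's inequality gives a basis with $\prod\|e_i\|\leq C(m)\det\Lambda$. The distance from each $e_i$ to the span of the others is then at least $\|e_i\|/C(m)$, which implies \eqref{eqn:reduced}.
\end{proof}

The induction needs a version of Theorem~\ref{thm:deform} for chains whose boundary lies in a prescribed lattice. Let $C(\cdot)$ be a positive function on the non-negative integers. We call a pair $X\subset X'$ of compact sets \emph{$(k,r,C)$-tame} if the following holds. For every $m$ and every lattice $\Gamma\subset\I_{k-1}(X)$ of rank at most $m$, there is a lattice $\Lambda\subset\I_k(X')$ of rank at most $C(m)$, such that every $T\in\I_k(X)$ with $\partial T\in\Gamma$ can be written as
\begin{equation}\label{eqn:tame}
\begin{gathered}
T=P+\partial S,\qquad P\in\Lambda,\quad S\in\I_{k+1}(X'),\\
\M(P)+r^{-1}\M(S)\leq C(m)\,\N_r(T).
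\end{gathered}
\end{equation}
This property is preserved when $r$ or $X'$ is enlarged.

\begin{thm}\label{thm:tame}
Given $n$, $k\geq0$ and $\ell\geq1$, there is a function $C$ such that $(X,X^r)$ is $(k,r,C)$-tame whenever $0<r\leq1$ and $X\subset M$ is compact with $\diam(X)\leq\ell r$.
\end{thm}

The proof is by induction on $k$. \emph{Until the end of that proof we fix $k$, and if $k\geq1$ we assume that Theorem~\ref{thm:tame} holds for $k-1$.}

\subsection{Cutting a chain into pieces}

\begin{lma}\label{lma:split}
Let $0<\eta\leq1$, and let $Y_1,Y_2$ be non-empty compact sets with $\diam(Y_1\cup Y_2)\leq\ell\eta$. Let $\Gamma\subset\I_{k-1}(Y_1\cup Y_2)$ be a lattice of rank at most $m$. Then there are lattices $\Gamma_i\subset\I_{k-1}(Y_i^{2\eta})$ of rank at most $C=C(n,k,\ell,m)$, such that every $T\in\I_k(Y_1\cup Y_2)$ with $\partial T\in\Gamma$ splits as $T=T_1+T_2$ with
\[
T_i\in\I_k(Y_i^{2\eta}),\qquad\partial T_i\in\Gamma_i,\qquad\N_\eta(T_i)\leq C\,\N_\eta(T).
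\]
\end{lma}
\begin{proof}
If $k=0$, take $T_1=T\rest Y_1$. Let $k\geq1$, and put $u=d(\cdot,Y_1)$ and $Y_0=Y_1^\eta\cap Y_2$. Passing to a subgroup, we may assume that $\Gamma$ consists of cycles.

We first choose the lattices. Take a basis $e_i$ of $\Gamma$ satisfying \eqref{eqn:reduced} for the mass norm. There is $t_0\in(0,\eta)$ for which all $e_i\rest\{u\leq t_0\}$ are integral and
\[
\sum_i\frac{\M\langle e_i,u,t_0\rangle}{\M(e_i)}\leq\frac{2m}{\eta}.
\]
By \eqref{eqn:reduced}, the homomorphism $Ee:=e\rest\{u\leq t_0\}$ satisfies
\begin{equation}\label{eqn:E}
\N_\eta(Ee)\leq C\,\M(e)\qquad\text{for all }e\in\Gamma.
\end{equation}
The currents $Ee$, $e-Ee$ and $\partial Ee$ are supported in $Y_1^\eta$, $Y_2$ and $Y_0$ respectively. Apply Theorem~\ref{thm:tame} in degree $k-1$ to the set $Y_0$, the scale $\eta$ and the lattice $\partial E\Gamma$. We obtain a lattice $\Lambda_0\subset\I_{k-1}(Y_0^\eta)$ of bounded rank. Since $Y_0^\eta\subset Y_1^{2\eta}\cap Y_2^{2\eta}$, we may set
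\[
\Gamma_1=E\Gamma+\Lambda_0,\qquad\Gamma_2=(1-E)\Gamma+\Lambda_0.
\]

Now let $T$ be given. Choose $t\in(0,\eta)$, depending on $T$, such that $T':=T\rest\{u\leq t\}$ is integral and $\M\langle T,u,t\rangle\leq2\M(T)/\eta$. The current
\[
Z:=\partial T'-E\partial T=\langle T,u,t\rangle+(\partial T)\rest\{u\leq t\}-(\partial T)\rest\{u\leq t_0\}
\]
is supported in $Y_0$. Its boundary $-\partial E\partial T$ lies in $\partial E\Gamma$, and \eqref{eqn:E} gives $\eta\,\N_\eta(Z)\leq C\,\N_\eta(T)$. Hence $Z=P_0+\partial S_0$ with $P_0\in\Lambda_0$, $S_0\in\I_k(Y_0^\eta)$ and
\[
\eta\,\M(P_0)+\M(S_0)\leq C\,\N_\eta(T).
\]
Put $T_1=T'-S_0$ and $T_2=T-T'+S_0$. They have the required supports, and
\[
\partial T_1=E\partial T+P_0\in\Gamma_1,\qquad\partial T_2=(1-E)\partial T-P_0\in\Gamma_2.
\]
The bounds on $\N_\eta(T_i)$ follow from the last two displays.
\end{proof}

\begin{lma}\label{lma:cover}
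Let $0<\delta\leq1$, and let $X$ be compact with $\diam(X)\leq\ell\delta$. Suppose that $(\bar B(y,\delta),\bar B(y,5\delta))$ is $(k,\delta,C')$-tame for every $y\in X$. Then $(X,X^{5\delta})$ is $(k,\delta,C'')$-tame, where the function $C''$ depends only on $n,k,\ell$ and $C'$.
\end{lma}
\begin{proof}
By volume comparison, $X$ is covered by balls $\bar B(y_a,\delta/2)$, $1\leq a\leq A$, with $y_a\in X$ and $A\leq A(n,\ell)$. Put $\eta=\delta/(4A)$ and $\delta_a=\delta/2+2(a-1)\eta$. Given $\Gamma$ of rank at most $m$, apply Lemma~\ref{lma:split} successively for $a=1,\dots,A-1$, with
\[
Y_1=\bar B(y_a,\delta_a),\qquad Y_2=\bigcup_{c>a}\bar B(y_c,\delta_a),
\]
each time to the second lattice of the previous step. We obtain lattices $\Gamma_a\subset\I_{k-1}(\bar B(y_a,\delta))$, of rank at most $C=C(n,k,\ell,m)$. Every $T\in\I_k(X)$ with $\partial T\in\Gamma$ is a sum $\sum T_a$ with
\[
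T_a\in\I_k(\bar B(y_a,\delta)),\qquad\partial T_a\in\Gamma_a,\qquad\N_\delta(T_a)\leq C\,\N_\delta(T).
\]
Apply the hypothesis to each $\Gamma_a$, and let $\Lambda$ be the sum of the resulting lattices.
\end{proof}

\subsection{Induction on the depth}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
By Lemma~\ref{lma:cover} with $\delta=r/100$, it suffices to prove the case $j=0$ of the following claim.

\begin{claim}\label{claim:depth}
For $0\leq j\leq J+1$ there is a function $C_j$, depending only on $n$ and $k$, such that $(\bar B(p,r),\bar B(p,5r))$ is $(k,r,C_j)$-tame whenever $r\leq1/100$ and $\nu^*(p,r)\geq j$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:depth}]
The claim is vacuous for $j=J+1$. Assume it for $j+1$, let $\nu^*(p,r)\geq j$, and take $h$ from Proposition~\ref{prop:compress}.

In case (a), let $Y$ be the image of $h_\tau$. It is a point, so $(Y,Y)$ is tame, with $P=T$ and $S=0$. In case (b), let $Y=\bar B(p',r')$ and $\delta=r'/200$. The induction hypothesis applies to all balls $\bar B(y,\delta)$ with $y\in Y$, so $(Y,Y^{5\delta})$ is tame at scale $\delta$ by Lemma~\ref{lma:cover}. In both cases $(Y,\bar B(p,5r))$ is $(k,r,C)$-tame, for a function $C$ depending only on $n$ and $k$.

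Given a lattice $\Gamma\subset\I_{k-1}(\bar B(p,r))$, let $\Lambda'$ be the lattice which this pair assigns to $(h_\tau)_\#\Gamma$, and set $\Lambda=\Lambda'+H\Gamma$. If $T\in\I_k(\bar B(p,r))$ and $\partial T\in\Gamma$, write $(h_\tau)_\#T=P'+\partial S'$ as in \eqref{eqn:tame}. By \eqref{eqn:homotopy},
\[
T=(P'+H\partial T)+\partial(S'+HT),
\]
and this decomposition satisfies \eqref{eqn:tame}.
\end{proof}

This completes the induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deform}]
Apply Theorem~\ref{thm:tame} in $M\times\R$, with $X=M\times\{0\}$, $r=1$ and $\Gamma=0$. Project to $M$, and let $\Lambda_k$ be the subgroup of cycles in the projected lattice.
\end{proof}

\section{Action of Lipschitz maps on homology}\label{sec:lip}

We first prove a local form of Theorem~\ref{thm:lip}.

\begin{prop}\label{prop:poly}
Given $n,\ell,L$, there is a finite set $\mathcal{P}\subset\Z[t]$ of monic polynomials with the following property. Let $0<r\leq1$, let $X\subset M$ be compact with $\diam(X)\leq\ell r$, and let $U\supset X^r$ be open. If $f:U\to U$ is locally $L$-Lipschitz and $f(U)\subset X$, then there is $Q\in\mathcal{P}$ such that $Q(f_*)=0$ on $H_*(U;G)$ for every abelian group $G$.
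\end{prop}
\begin{proof}
Constants in this proof depend only on $n,\ell,L$. Put $\eta=r/(n+1)$, $X_k=X^{k\eta}$ and $\Lambda_{-1}=0$. For $k=0,\dots,n$, apply Theorem~\ref{thm:tame} to $X_k$ at scale $\eta$, with $\Gamma=\Lambda_{k-1}$. This gives lattices $\Lambda_k\subset\I_k(X_{k+1})$ of rank at most $C$. Since $\partial P=\partial T$ in \eqref{eqn:tame}, at each step we may replace $\Lambda_k$ by the subgroup of elements with boundary in $\Lambda_{k-1}$. Then $\Lambda_*$ is a chain complex of currents in $U$. Denote the inclusion by $\iota$.

Let $F_*$ be a free chain complex in non-negative degrees, and let $\varphi:F_*\to\I_*(X)$ be a chain map. We construct, by induction on the degree, a chain map $A:F_*\to\Lambda_*$ and homomorphisms $K:F_k\to\I_{k+1}(X_{k+1})$ with
\begin{equation}\label{eqn:absorb}
\varphi-A=\partial K+K\partial.
\end{equation}
For a basis element $e\in F_k$ with $k\leq n$, the current $T=\varphi e-K\partial e$ lies in $\I_k(X_k)$, and $\partial T=A\partial e\in\Lambda_{k-1}$. Write $T=P+\partial S$ as in \eqref{eqn:tame}, and set $Ae=P$ and $Ke=S$. In degrees above $n$ both maps are zero.

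First let $F_*$ be the Lipschitz singular chain complex of $U$, and let $\varphi$ be induced by $f$. Then \eqref{eqn:absorb} shows that
\begin{equation}\label{eqn:image}
f_*H_*(U;G)\subset\iota_*H_*(\Lambda\otimes G).
\end{equation}

Next let $F_*=\Lambda_*$ and $\varphi=f_\#$, using bases which satisfy \eqref{eqn:reduced} for the norm $\N_\eta$. We show by induction on $k$ that
\begin{equation}\label{eqn:norm}
\N_\eta(Ae)+\eta^{-1}\M(Ke)\leq C\,\N_\eta(e)
\end{equation}
on the real span of $\Lambda_k$. By \eqref{eqn:reduced}, it suffices to check this on a basis element $e$. As $\N_\eta(\partial e)=\M(\partial e)$, the induction hypothesis gives
\[
\N_\eta(T)\leq\M(f_\#e)+\M(K\partial e)+\eta\,\M(A\partial e)\leq C\,\N_\eta(e).
\]
Now \eqref{eqn:norm} follows from \eqref{eqn:tame} and $\partial P=\partial T$.

Thus $A$ is an integer matrix of bounded size and bounded spectral radius, although its entries need not be bounded. Its characteristic polynomial $Q_A$ therefore belongs to a finite set depending only on $n,\ell,L$. By \eqref{eqn:absorb} we have $f_*\iota_*=\iota_*A_*$, so $Q_A(f_*)\iota_*=0$ by the Cayley-Hamilton theorem. In view of \eqref{eqn:image}, we can take $Q(t)=t\,Q_A(t)$.
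\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Apply Proposition~\ref{prop:poly} with $U=M\times\R$, $X=M\times\{0\}$ and $r=1$, to the map $(x,s)\mapsto(f(x),0)$.
\end{proof}

We now turn to isometries which move every point by a small amount. The diameter of $M$ is not restricted here.

\begin{prop}\label{prop:small}
There are $\e_0(n)>0$ and $N(n)\in\mathbb{N}$ with the following property. If $z$ is an isometry of $M$ with $d(x,zx)\leq\e_0$ for all $x$, then $z_*^N-1$ is nilpotent on $H_*(M;\K)$ for every field $\K$.
\end{prop}
\begin{proof}
Take $\mathcal{P}$ from Proposition~\ref{prop:poly} with $\ell=L=2$. Let $E$ be the sum of the degrees of its members, and put
\[
N=E!,\qquad Q(t)=(t^{N+1}-t)^E,\qquad\mu=\deg Q,\qquad\theta=300^{-J-1}.
\]
Define $\sigma_k=(\theta/3)^{n+1-k}$ for $0\leq k\leq n+1$, and $\e_0=\sigma_0/((n+1)\mu)$. Homology is taken with coefficients in $\K$.

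\begin{claim}\label{claim:local}
Let $q\in M$ and $\sigma_1\leq R_0\leq1$. Then the homomorphism $Q(z_*):H_*(B(q,\theta R_0))\to H_*(B(q,R_0))$ is zero.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:local}]
Put $R_i=300^{-i}R_0$. By Lemma~\ref{lma:string}, for some $0\leq i\leq J$ the annulus $\{R_{i+1}\leq\rho_q\leq R_i/30\}$ has no $(q,R_i)$-exceptional point. Put $s=R_{i+1}$, so that $R_i/30=10s$ and $s\geq\theta R_0\geq\mu\e_0$. Let $\Phi_t$ be the flow of Lemma~\ref{lma:flow}. For $t\geq0$ it maps each ball $B(q,s')$ with $s<s'\leq10s$ into itself. The map $\Phi:=\Phi_{36s}$ sends $B(q,10s)$ into $X:=\bar B(q,s)$, and $|d\Phi|\leq2$ there.

Let $U=B(q,3s)$. For $0\leq a\leq\mu$ we have $z^aU\subset B(q,4s)$, so $f_a:=\Phi\circ z^a$ is a locally $2$-Lipschitz map from $U$ to $X$. As self-maps of $U$, we have $f_0\simeq\mathrm{id}$, and $f_{a+1}\simeq f_1\circ f_a$ through $\Phi\circ z\circ\Phi_t\circ z^a$. Hence $(f_a)_*=\zeta^a$ on $H_*(U)$, where $\zeta=(f_1)_*$.

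By Proposition~\ref{prop:poly}, each of $\zeta,\zeta^2,\dots,\zeta^{E+1}$ is annihilated by a member of $\mathcal{P}$. In particular, $\zeta$ has a minimal polynomial of degree at most $E$. If $\lambda\in\bar\K$ is one of its roots, then $\lambda,\dots,\lambda^{E+1}$ all lie among the at most $E$ roots of the members of $\mathcal{P}$. Two of these powers coincide, so $\lambda=0$ or $\lambda^N=1$. It follows that $Q(\zeta)=0$.

Finally, $f_a\simeq z^a$ as maps from $U$ to $B(q,10s)$. So $Q(z_*)$ vanishes as a map from $H_*(U)$ to $H_*(B(q,10s))$. The claim follows, because $B(q,\theta R_0)\subset U$ and $B(q,10s)\subset B(q,R_0)$.
\end{proof}

Let $\psi=Q(z_\#)$ act on singular chains. It moves supports by at most $\mu\e_0$. Let $C_*$ be the subcomplex generated by the simplices of diameter less than $\sigma_0$, which computes $H_*(M)$. For $k=0,\dots,n+1$ we construct a homomorphism $K_k$, from $C_{<k}$ to singular chains, such that
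\[
\psi^k=\partial K_k+K_k\partial\qquad\text{on }C_{<k},
\]
and such that $K_k\Delta$ lies within distance $\sigma_k+k\mu\e_0$ of $\Delta$, for every simplex $\Delta$.

For $k=0$ there is nothing to do. Given $K_k$ with $k\leq n$, let $\Delta\in C_k$ be a simplex and $q$ a point of it. The chain $c=\psi^k\Delta-K_k\partial\Delta$ is a cycle in $B(q,3\sigma_k)=B(q,\theta\sigma_{k+1})$. By Claim~\ref{claim:local}, $\psi c=\partial c'$ for a chain $c'$ in $B(q,\sigma_{k+1})$. Set $K_{k+1}\Delta=c'$, and $K_{k+1}=\psi K_k$ in lower degrees. This has the required properties.

For $k=n+1$ we obtain $Q(z_*)^{n+1}=0$ on $H_*(M)$. Since $z_*$ is invertible, $z_*^N-1$ is nilpotent.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

In this section $M$ is closed and connected. We will use the following standard fact \cite{Br}: a central element $z$ of a group $G$ acts trivially on $H_*(G;W)$, for any $G$-module $W$. Consequently,
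\begin{equation}\label{eqn:center}
H_*(G;W)=0\qquad\text{if }z-1\text{ is invertible on }W.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Take $\e_0$ and $N$ from Proposition~\ref{prop:small} in dimension $n+1$, and put $\e(n)=\e_0/4$. Let $\hat M\to M$ be the cover with deck group $G=\pi_1(M)/\ker\chi$, and fix $\hat p\in\hat M$. The group $G$ is generated by the elements $z$ with $d(\hat p,z\hat p)\leq2\diam(M)$. One of them satisfies $\chi(z)^N\neq1$.

As $G$ is abelian, $z$ moves all points of the orbit $G\hat p$ by the same amount. Hence it moves every point of $\hat M$ by at most $4\diam(M)\leq\e_0$. Proposition~\ref{prop:small}, applied to $\hat M\times\R$, shows that $z^N$ is unipotent on $H_j(\hat M;\K)$. So $z^N-1$ is invertible on $W_j:=H_j(\hat M;\K)\otimes\K_\chi$, and $H_*(G;W_j)=0$ for all $j$ by \eqref{eqn:center}. The Cartan-Leray spectral sequence gives $H_*(M;\K_\chi)=0$.
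\end{proof}

From now on $M$ is almost non-negatively curved, and $\tilde M$ is its universal cover. Theorem~\ref{thm:vanish} and Gromov's bounds then apply to every finite cover of $M$, whatever its degree.

\begin{lma}\label{lma:betti}
The group $H_*(\tilde M;\Z)$ is finitely generated, and there is $B=B(n)$ such that $\dim H_*(\tilde M;\F_p)\leq B$ for every prime $p$.
\end{lma}
\begin{proof}
By Theorem~\ref{thm:KPT}(iii), a finite cover $M'$ fibers over a nilmanifold $Y$ with closed simply connected fiber $F$. Then $\tilde M\simeq F$, which proves the first assertion. After a further finite cover, $\pi_1(Y)$ acts trivially on $H_*(F;\F_p)$. For Betti numbers over $\F_p$, the Serre spectral sequence gives
\[
b_j(F)\leq b_j(M')+\sum_{i\geq2}b_i(Y)\,b_{j-i+1}(F).
\]
The Betti numbers of $M'$ and $Y$ are bounded in terms of $n$ by \cite{G2}. The result follows by induction on $j$.
\end{proof}

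\begin{lma}\label{lma:modp}
Suppose $\pi=\pi_1(M)$ is nilpotent. For every prime $p$, some subgroup of $\pi$ of index at most $B!\,N^B$ acts on $H_*(\tilde M;\F_p)$ through a $p$-group. Here $N=N(n)$ is the constant of Theorem~\ref{thm:vanish}.
\end{lma}
\begin{proof}
Let $\K=\bar\F_p$ and $V=H_*(\tilde M;\K)$. The image of $\pi$ in the automorphism group of $H_*(\tilde M;\F_p)$ is a finite nilpotent group. It is therefore a product $G_p\times G'$, where $G_p$ is a $p$-group and $|G'|$ is prime to $p$. We must show that $|G'|\leq B!\,N^B$.

The nilpotent group $G'$ acts by monomial matrices in some basis of $V$, see \cite[\S8.5, \S15.5]{Se}. The subgroup $D$ of diagonal matrices has index at most $B!$. Let $\pi'\subset\pi$ be the preimage of $G_p\times D$, and let $M'$ be the corresponding finite cover. We regard characters of $D$ as characters of $\pi'$. Decompose $V=\bigoplus V_\psi$ into weight spaces of $D$. Each $V_\psi$ is a graded $\pi'$-module, all of whose composition factors are $\K_\psi$.

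\begin{claim}\label{claim:weight}
If $V_\chi\neq0$, then $H_*(M';\K_{\chi^{-1}})\neq0$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:weight}]
A nilpotent group has vanishing homology with coefficients in a non-trivial character. Indeed, if the character is non-trivial on the center, this is \eqref{eqn:center}. Otherwise it follows by induction on the nilpotency class, from the Hochschild-Serre spectral sequence of the center.

Hence in the spectral sequence
\[
E^2_{ij}=H_i\big(\pi';H_j(\tilde M;\K)\otimes\K_{\chi^{-1}}\big)\ \Longrightarrow\ H_{i+j}(M';\K_{\chi^{-1}}),
\]
only the summand $V_\chi$ contributes. Let $j$ be the lowest degree in which $V_\chi$ is non-zero. The rows below $j$ vanish, so $E^2_{0j}$ survives. It is the module of coinvariants of a module with a trivial one-dimensional quotient, so it is non-zero.
\end{proof}

By Claim~\ref{claim:weight} and Theorem~\ref{thm:vanish}, every weight $\chi$ of $D$ on $V$ satisfies $\chi^N=1$. As $D$ acts faithfully and $\dim V\leq B$, we get $|D|\leq N^B$.
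\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:KPT}(ii), after passing to a cover of bounded degree we may assume that $\pi=\pi_1(M)$ is nilpotent. Let $\pi_0$ be the intersection of all subgroups of $\pi$ of index at most $B!\,N^B$. The number of generators of $\pi$ is bounded in terms of $n$ by \cite{G1}, and hence so is the index of $\pi_0$.

Let $\mathfrak{a}$ be the augmentation ideal of $\Z[\pi_0]$. By Lemma~\ref{lma:modp}, $\pi_0$ acts on $H_*(\tilde M;\F_p)$ through a $p$-group, for every prime $p$. So $\mathfrak{a}^B$ annihilates this space.

Let $A=H_j(\tilde M;\Z)$. Since $A/pA$ embeds in $H_j(\tilde M;\F_p)$, we have
\[
\mathfrak{a}^BA\subset pA\qquad\text{for every prime }p.
\]
As $A$ is finitely generated, it follows that $\mathfrak{a}^BA$ lies in the torsion subgroup of $A$. Write the order of this subgroup as a product $m=p_1\cdots p_l$ of primes. Then $\mathfrak{a}^{Bl}A\subset mA$, and $mA$ is torsion free. Therefore $\mathfrak{a}^{B(l+1)}A=0$.

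Thus the nilpotent group $\pi_0$ acts nilpotently on every $H_j(\tilde M;\Z)$. A connected CW complex with nilpotent fundamental group is a nilpotent space if and only if this group acts nilpotently on the integral homology of the universal cover \cite[Chapter II, \S2]{HMR}. Hence $\tilde M/\pi_0$ is a nilpotent space.
\end{proof}

\end{document}
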